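\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\DD}{\mathbb D}
\newcommand{\LL}{\mathcal L}
\newcommand{\ep}{\epsilon}
\newcommand{\wh}{\widehat}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\area}{\operatorname{area}}

\title{The exact connectivity threshold for the adjacency graph\\ of holes of a Brownian loop soup cluster}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Call two complementary components of a planar compact set adjacent if their boundaries meet. We determine exactly when the resulting graph is connected for the closure of a Brownian loop soup cluster. It is a.s.\ connected for every central charge $c<1$. At $c=1$ the closure is a Sierpi\'nski carpet and the graph has no edges. For $c<1$ we prove more: any two points off the cluster can be joined, inside any connected open set containing them, by a path which meets the cluster only finitely often.

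The proof places the subcritical soup inside a critical one. Level lines of the associated Gaussian free field give crossings which meet the critical cluster in a set of arbitrarily small dimension. We then bypass every point of this set by erasing loops from the subcritical soup in a way which does not change the field.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Overview}

Let $D\subset\mathbb C$ be a bounded simply connected domain. Let $\LL^c$ be a Brownian loop soup in $D$ with central charge $c>0$, i.e., a Poisson collection of loops in $D$ with intensity $\frac c2\mu$, where $\mu$ is the Brownian loop measure~\cite{LW}. Two loops are in the same \emph{cluster} if they are linked by a finite chain of intersecting loops. A \emph{hole} of a compact set $K$ is a connected component of $\mathbb C\setminus K$, and two distinct holes are \emph{adjacent} if their boundaries meet. Our subject is the adjacency graph of holes when $K$ is the closure of a cluster. For $c>1$ there is a single dense cluster~\cite{SW}, so the range of interest is $c\in(0,1]$.

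Connectivity questions of this type go back to problems of Burdzy and Werner about a single Brownian path; see~\cite{Bur} and~\cite[Open Problem (4)]{MP}. Duplantier, Miller and Sheffield~\cite[Question 11.2]{DMS} posed the question for SLE$_\kappa$ with $\kappa\in(4,8)$. Gwynne and Pfeffer~\cite{GP} proved connectivity for $\kappa\le\kappa_0\approx5.6158$ and asked for the exact range. Kavvadias, Miller and Schoug~\cite{KMS} showed that connectivity implies conformal removability of SLE$_\kappa$. Liu and Zhuang~\cite{LZ} showed that for $\kappa$ near $8$ the curve contains a Sierpi\'nski carpet, so that the graph is disconnected. They conjectured that a single critical value separates the two behaviors and that a carpet is present at this value.

We do not locate the critical value for SLE. We prove that this picture holds for loop soup clusters, with $c$ in the role of $\kappa$, and we find the critical value exactly.

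\begin{thm}\label{main}
Almost surely, the following holds for the closure $K$ of every cluster of $\LL^c$.
\begin{enumerate}
\item[(i)] If $c\in(0,1)$, the adjacency graph of holes of $K$ is connected.
\item[(ii)] If $c=1$, then $K$ is homeomorphic to the Sierpi\'nski carpet and no two holes are adjacent.
\end{enumerate}
\end{thm}

Part (ii) follows quickly from known results, and the work lies in part (i). We prove a local version of it. Say that a compact set $K$ is \emph{finitely crossable} if it is nowhere dense and, for every connected open set $G\subset \mathbb C$, any two points of $G\setminus K$ are joined by a path in $G$ which meets $K$ in finitely many points. Such a path contains a simple path, which passes through a finite chain of adjacent holes. So Theorem~\ref{main}(i) is a consequence of the next statement.

\begin{thm}\label{crossable}
For $c\in(0,1)$, a.s.\ the closure of every cluster of $\LL^c$ is finitely crossable.
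\end{thm}

\begin{cor}\label{dust}
Let $K$ be the closure of a cluster of $\LL^c$ with $c<1$. Almost surely, every point of $K$ is surrounded by arbitrarily small Jordan curves which meet $K$ in a finite set. The set of points of $K$ which are not on the boundary of any hole is totally disconnected.
\end{cor}
\begin{proof}
Cover a small annulus around the point by two overlapping sectors. Pick a point off $K$ in each of the two overlaps, and join these points within each sector using Theorem~\ref{crossable}. The resulting closed path has winding number $\pm1$, so it contains a Jordan curve around the point. Every point of $K$ on this curve is on the boundary of a hole, which gives the second assertion.
\end{proof}

The earlier work closest to ours is that of Aru and Sep\'ulveda~\cite{AS}, who found the exact connectivity threshold for two-valued sets of the Gaussian free field (GFF). Those sets have dimension less than two and are built directly from SLE-type curves. A loop soup cluster has dimension two, and for $c<1$ we have no such description of its holes. Connectivity is also known for the SLE fan~\cite{DKM}. Gao, Li and Qian~\cite{GLQ} showed that double points on cluster boundaries form a set of positive dimension precisely when $c<1$. Theorem~\ref{main} shows that the global connectivity of the holes has the same threshold as this local phenomenon. For SLE$_\kappa$, by contrast, adjacent holes exist for all $\kappa\in(4,8)$, but connectivity fails near $8$.

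\subsection{Approach and outline}

We obtain $\LL^c$ from a critical soup $\LL^1$ by coloring each loop black with probability $c$ and white otherwise, and keeping the black loops. The critical soup is coupled with a GFF $\Phi$. Section~\ref{sec-gff} reviews this coupling and states two theorems, from which we deduce Theorem~\ref{crossable} in Section~\ref{sec-reduce}.

The first, proved in Section~\ref{sec-cell}, concerns $\Phi$ alone. It produces crossings which meet a critical cluster in a set $E$ of arbitrarily small Hausdorff dimension. The idea is to descend from the height of the cluster to height zero in many small steps. The heights used stay bounded as the step size tends to zero.

The second, proved in Section~\ref{sec-encircle}, says that every point of such a set $E$ is surrounded by small curves which meet a given black cluster finitely often. A Brownian path is an SLE$_2$ curve with loops attached~\cite{LW,SS}. If we detach the large loops and color them white, the critical clusters do not change, so neither does $\Phi$. The black set, however, becomes thin enough to be cut. Hence, \emph{conditionally on $\Phi$}, every annulus has a positive chance of containing a finite cut. Near points of bounded height this chance is uniformly positive on a positive fraction of scales, which is enough for a union bound over $E$. The idea of changing the loops while keeping their union fixed is in the spirit of the resampling properties in~\cite{Wer}.

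Section~\ref{sec-open} lists some open problems.

\subsection{Subsets and unions of clusters}

Theorem~\ref{crossable} passes to other Brownian sets. The case of one path, which is the setting of the questions of Burdzy and Werner, corresponds to $c\downarrow0$. At the other extreme, one can superimpose clusters whose central charges have an arbitrarily large sum.

\begin{cor}
Let $K_1,\dots,K_m$ be independent. Suppose that each is either the range of a planar Brownian motion run for unit time or the closure of a cluster of a soup with central charge less than $1$. Then $K_1\cup\dots\cup K_m$ is a.s.\ finitely crossable.
\end{cor}
\begin{proof}
A closed subset of a finitely crossable set is finitely crossable. So $\mu$-a.e.\ loop is finitely crossable. By scaling, so is a Brownian bridge of duration $2$, whose first half has a law equivalent to that of Brownian motion. This proves the case $m=1$.

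For the induction step it suffices to treat a fixed $G$ and fixed endpoints. Condition on $K'=K_1\cup\dots\cup K_{m-1}$ and take a simple path in $G$ which meets $K'$ in a finite set. Almost surely $K_m$ misses this set. Keep short pieces of the path around these points, and reroute the other pieces inside $G\setminus K'$ so that they meet $K_m$ finitely often.
\end{proof}

\section{A free field description of loop soup clusters}\label{sec-gff}

We normalize the Green's function by $G_D(x,y)\sim\frac1{2\pi}\log\frac1{|x-y|}$, run Brownian motion with generator $\Delta$, and set $\lambda=\sqrt{\pi/8}$. Events defined by the existence of a path are analytic sets, and we work with completed probability measures.

\subsection{Loop soup background}

The following coupling is due to Le Jan, Lupu, Qian--Werner and Aru--Lupu--Sep\'ulveda~\cite{LJ,Lup,QW,ALS2,ALS3}.

\begin{thm}\label{coupling}
\begin{enumerate}
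\item[(a)] The closures of the clusters of $\LL^1$ are disjoint compact subsets of $D$. For each $\ep>0$, finitely many have diameter larger than $\ep$. A fixed point a.s.\ lies in none of them. Given the outermost clusters, the loops in their bounded holes form independent critical soups.
\item[(b)] There is a zero-boundary GFF $\Phi$ in $D$ which is a measurable function of the cluster closures and of independent fair signs attached to them. The centered occupation field of $\LL^1$ is half the Wick square of $\Phi$.
\item[(c)] The outer boundaries of the outermost clusters are the CLE$_4$ level loops of $\Phi$, inside which $\Phi$ has boundary values $\pm2\lambda$. Inside such a loop, the closure of the cluster is the first passage set of the field from $\pm2\lambda$ to $0$.
\end{enumerate}
\end{thm}

\begin{lem}\label{small}
Consider a soup with central charge $c\le1$ in a bounded domain. The largest diameter of a cluster formed by its loops of diameter at most $\delta$ tends to $0$ a.s.\ as $\delta\to0$.
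\end{lem}
\begin{proof}
View the soup as a part of a critical soup in a larger disk, and fix $x$ and $R>0$. By Theorem~\ref{coupling}(a), there is $r\in(0,R)$ such that with positive probability no cluster joins $B(x,r)$ to $\partial B(x,R)$. The event that loops of diameter at most $\delta$ make this connection for every $\delta$ is a tail event, so it has probability zero. Now cover the closure of the domain by finitely many such balls.
\end{proof}

We use two further results. The first is the decomposition of Sapozhnikov and Shiraishi~\cite{SS}, combined with the convergence of loop-erased random walk~\cite{LSW2}; see also~\cite{BS}.

\begin{thm}\label{lerw}
Consider Brownian motion stopped on exiting a disk. Its range has the law of the union of a radial SLE$_2$ curve, from the exit point to the starting point, and the loops which this curve meets in an independent soup of central charge $2$ in the disk.
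\end{thm}

In the chordal case, the filling of the analogous union is the conformal restriction sample of exponent $1$~\cite{LSW1,LW}. Adding clusters to it gives the generalized chordal restriction measure of central charge $c$ and exponent $1$. This measure was constructed from SLE curves by Qian~\cite{Qia}, and its uniqueness was proved by Cai and Gao~\cite{CG}. We need the following consequence.

\begin{thm}\label{restriction}
Let $c=(3\kappa-8)(6-\kappa)/(2\kappa)$ with $\kappa\in(8/3,4)$, so that $c\in(0,1)$. To a chordal restriction sample of exponent $1$, add the clusters which it meets in an independent soup of central charge $c$, take the closure, and fill it in. The right boundary of this set is an SLE$_\kappa(\kappa-2)$ with force point on its left. Given this curve, the left boundary is an SLE$_\kappa(\kappa-4)$ in the domain to its left, with force point on its right.
\end{thm}

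Since $\kappa-4<\kappa/2-2$, the two boundaries a.s.\ meet at points arbitrarily close to, and distinct from, their starting point.

\subsection{Definition of cells}\label{sec-cells}

A \emph{$b$-bounded local set} is a closed set $A$ determined by $\Phi$, with $A\cup\partial D$ connected, which has the following property. There is a function $h_A$ with $|h_A|\le b$ such that, given $(A,h_A)$, the field $\Phi-h_A$ is a zero-boundary GFF in $D\setminus A$.

Consider a GFF with constant boundary value $v$ in a Jordan domain $O$, and let $a\in(0,\lambda]$. The \emph{two-valued set} $\mathbb A_{-a,2\lambda-a}$ is a local set determined by the field. Its complementary components in $O$ are Jordan domains, in which the field has constant boundary value $v-a$ or $v-a+2\lambda$. We call this value the \emph{height} of the component. We recall the following facts from~\cite{ASW,AS,ALS1,ALS2}.

\begin{itemize}
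\item[(T1)] For distinct $x,y\in\partial O$, the set contains a level line $\zeta$ from $x$ to $y$. This is an SLE$_4(a/\lambda-2;-a/\lambda)$ with boundary value $v-a$ on its right. Each component of $O\setminus\zeta$ on the right of $\zeta$ is bounded by a piece of $\zeta$ and an arc of $\partial O$, with common endpoints $x',y'$. It contains a component of height $v-a$ with $x'$ and $y'$ on its boundary, namely the region between $\zeta$ and the returning level line from $y'$ to $x'$.
\item[(T2)] For $a=\lambda$, the part of the set inside $O$ is a locally finite union of disjoint crosscuts, and every component touches $\partial O$. A fixed point a.s.\ lies in a component, of height $v\pm\lambda$ with equal probabilities.
\item[(T3)] For $u\le v-a$, the first passage set to level $u$ is obtained by exploring $\mathbb A_{-a,2\lambda-a}$ and then the first passage sets to level $u$ in its components. In particular, components of height $u$ are holes of the first passage set. The same holds for the CLE$_4$ set $\mathbb A_{-2\lambda,2\lambda}$ when $u\le v-2\lambda$.
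\item[(T4)] For $u<v$, the first passage set to level $u$ can be coupled to contain a Poisson process of Brownian excursions from $\partial O$, with intensity proportional to $(v-u)^2$.
\end{itemize}

Fix a rational point of $D$. Let $O_*$ be the interior of the CLE$_4$ loop around it, and let $\wh K\subset\overline{O_*}$ be the closure of the corresponding critical cluster. By symmetry we may assume that $O_*$ has height $2\lambda$. A \emph{cell} is a domain obtained from $O_*$ by finitely many steps of the following kind: in the current domain, of height $v>0$, explore $\mathbb A_{-a,2\lambda-a}$ for some $a\le v\wedge\lambda$ with $a/\lambda$ rational, and pass to the component containing a given rational point.

There are countably many such recipes. If all heights revealed by a recipe are at most $b$ in absolute value, the boundary of the cell lies in a $b$-bounded local set~\cite{ASW}. By (T3), \emph{cells of height $0$ are disjoint from $\wh K$}.

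By Theorem~\ref{coupling}(a), each critical cluster is surrounded by finitely many others, and is an outermost cluster of the soup in $D$ or in a hole. It therefore suffices to prove our theorems for $\wh K$ and the black clusters inside it.

\begin{proof}[Proof of Theorem~\ref{main}(ii)]
The set $\wh K$ is obtained by iterating CLE$_4$ in $O_*$ until the height reaches $0$. So its holes, including the unbounded one, are bounded by distinct loops of a nested CLE$_4$, which are disjoint Jordan curves. Their diameters tend to zero by the local finiteness of first passage sets~\cite{ALS2}, and $\wh K$ has empty interior. Whyburn's theorem~\cite{Why} shows that $\wh K$ is a Sierpi\'nski carpet.
\end{proof}

\subsection{Encircled points}

From now on $c\in(0,1)$ is fixed.

\begin{defn}
A point $z$ is \emph{encircled} if, for the closure $K$ of each black cluster, there are arbitrarily small Jordan curves which surround $z$ and meet $K$ in a finite set.
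\end{defn}

\begin{thm}\label{cell}
Let $O$ be a cell of height $v\in\{\lambda,2\lambda,\dots\}$ and let $\eta>0$. Let $x,y\in\partial O$ be chosen conditionally independently of the field in $O$. Almost surely, there is a continuum $S\subset\overline O$ containing $x$ and $y$ such that $S\cap\wh K$ is covered by countably many sets of Hausdorff dimension less than $\eta$. These sets are determined by $\Phi,x,y$. Each lies on the boundary of a cell obtained from $O$ by revealing only heights in $[0,v+2\lambda]$.
\end{thm}

\begin{thm}\label{encircle}
For each $b>0$ there is $\eta=\eta(b,c)>0$ with the following property. Let $A$ be a $b$-bounded local set, and let $E\subset A\cap D$ be a set determined by $\Phi$ whose Hausdorff dimension is less than $\eta$. Then a.s.\ every point of $E$ is encircled.
\end{thm}

The two statements fit together because the bound on the heights in Theorem~\ref{cell} does not depend on $\eta$.

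\section{Reducing to a crossing of a single cell}\label{sec-reduce}

We first introduce notation for conformal maps. For a closed dyadic arc $I\subset\partial\DD$ of generation $l\ge0$, set
\[
Q_I=\{ru:u\in I,\ 1-2^{-l}\le r\le1\},\qquad B_I=Q_I\cap\{|z|\le1-2^{-l-1}\}.
\]
Let $\phi$ be a conformal map from $\DD$ onto a bounded Jordan domain $O$, and let $d_I=\diam\phi(B_I)$. The Koebe distortion theorem gives
\begin{equation}\label{whitney}
\sum_I d_I^2\le C\area(O),
\end{equation}
with $C$ universal. If $z\in Q_I$, we can go from $B_I$ to $z$ through a chain of boxes $B_J$, at most one of each generation, with $J\subset I$ and $z\in Q_J$. So the distance from $\phi(z)$ to any point of $\phi(B_I)$ is at most the sum of the corresponding $d_J$.

\begin{lem}\label{diameter}
For a GFF with constant boundary value in a bounded Jordan domain $O$, let $\Delta$ be the supremum of the diameters of the components of $O\setminus\mathbb A_{-\lambda,\lambda}$. Then $\EE[\Delta^2]\le C\area(O)$, with $C$ universal.
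\end{lem}
\begin{proof}
Sample the two-valued set in $\DD$ and apply $\phi$. For $l\ge k\ge 0$, let $\mathcal J_{k,l}$ be the set of arcs $J$ of generation $l$ such that $Q_J$ meets a component of diameter larger than $2^{-k-1}$.

By (T3) and (T4), the components of height $v-\lambda$ avoid a Poisson process of excursions. By scale invariance, the excursions which separate $Q_J$ from the points at distance $2^{-k-3}$ from it have mass at least a constant times $l-k$, once $l-k$ is large. The same applies to the components of height $v+\lambda$, by symmetry. Thus $\PP[J\in\mathcal J_{k,l}]\le C2^{-\alpha(l-k)}$ for some $\alpha>0$.

Given a component, take the least $k\ge0$ for which its diameter exceeds $2^{-k-1}$. The component touches $\partial\DD$, so it is covered by a bounded number of consecutive sets $Q_I$ of generation $k$. Its image therefore has diameter at most $C\sum_{l\ge k}\max_{J\in\mathcal J_{k,l}}d_J$. By the Cauchy--Schwarz inequality and~\eqref{whitney},
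\[
\EE[\Delta^2]\le C\sum_{k\ge0}\sum_{l\ge k}(l-k+1)^2\,2^{-\alpha(l-k)}\sum_{J\text{ of generation }l}d_J^2\le C\area(O).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{crossable}, assuming Theorems~\ref{cell} and~\ref{encircle}]
Let $K\subset\wh K$ be the closure of a black cluster. Almost surely $\wh K$ contains no rational point, so $K$ is nowhere dense. Fix a polygonal path $\sigma_0$ with rational vertices, from $w$ to $w'$, and a rational $\ep>0$. It suffices to join $w$ to $w'$ within distance $4\ep$ of $\sigma_0$ by a path which meets $K$ in a finite set.

\emph{Step 1: small cells.} Starting from $O_*$, repeatedly explore $\mathbb A_{-\lambda,\lambda}$ in all cells of positive height. Call the cells of positive height after $n$ rounds \emph{live}. The height at a fixed point performs a simple random walk stopped at $0$, so the expected total area of the live cells tends to zero. By Lemma~\ref{diameter}, their largest diameter tends to zero in probability, hence a.s.\ by monotonicity.

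Choose $n$ so that all live cells have diameter less than $\ep$, and each of $w,w'$ lies outside $\overline{O_*}$ or in a cell of height $0$. As there are countably many choices, we may treat $n$ as deterministic. Set $b=(n+4)\lambda$ and $\eta=\eta(b,c)$.

\emph{Step 2: a path which changes cells countably often.} By the Schoenflies theorem, we can perturb $\sigma_0$ so that it visits $\partial O_*$ at finitely many times. By (T2) and the same theorem, a piece of path inside a cell can be perturbed so that its visits to the two-valued set of that cell accumulate only at the ends of the piece. The perturbation can be arbitrarily small and can tend to zero at the ends.

Do this for $n$ rounds, with errors tending to zero along the countably many pieces in each round. We get a path $\sigma$ from $w$ to $w'$ within distance $\ep$ of $\sigma_0$, and a countable compact set of times $\Theta$, with the following properties. Each point of $\sigma(\Theta)$ is on the boundary of a cell from the first $n$ rounds. On each interval of the complement of $\Theta$, the path stays in one live cell or stays off $\wh K$. We make these choices using only the first $n$ rounds of exploration.

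\emph{Step 3: a continuum covered by good curves.} For each interval spent in a live cell, apply Theorem~\ref{cell} to the cell and the two endpoints of that piece of $\sigma$. Call the resulting continua $S_1,S_2,\dots$. By countably many applications of Theorem~\ref{encircle}, a.s.\ all points of $\sigma(\Theta)$ and of the sets $S_i\cap\wh K$ are encircled.

Call a Jordan curve \emph{good} if it meets $K$ in a finite set and has diameter less than $\ep\wedge\dist(\{w,w'\},K)$. Encircled points and points off $K$ are surrounded by good curves. Cover the compact set $\sigma(\Theta)$ by the interiors of finitely many good curves. These interiors also contain all but finitely many of the pieces of $\sigma$ between times of $\Theta$. Replace each remaining piece which is in a live cell by the corresponding $S_i$. The result is a continuum $S$ which contains $w$ and $w'$ and lies within distance $2\ep$ of $\sigma_0$. Every point of $S$ is surrounded by a good curve.

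\emph{Step 4: conclusion.} Cover $S$ by the interiors of finitely many good curves, each meeting $S$ and none contained in another. Since $S$ is connected, there is a chain of overlapping interiors leading from $w$ to $w'$. Two bounded Jordan domains which overlap and are not nested have intersecting boundaries. So the union of the curves in the chain is path connected, and it meets $K$ in a finite set. The first and last curves can be joined to $w$ and $w'$ by short segments which miss $K$.
\end{proof}

\section{Proof of Theorem~\ref{cell}}\label{sec-cell}

When $a$ is small, the level line in (T1) rarely touches the boundary on its right. We need this fact in the Euclidean metric of an arbitrary Jordan domain.

\begin{lem}\label{dimension}
In the setting of (T1), suppose that $O$ is bounded and $a<\lambda/2$. Let $R$ be the intersection of $\zeta$ with the closed arc of $\partial O$ on its right. Then a.s.\ $\dim R\le2a/\lambda$.
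\end{lem}
\begin{proof}
First consider the curve in the half-plane, from $0$ to $\infty$. Let $g_t$ be its Loewner maps, $\xi_t$ its driving function and $V^L_t,V^R_t$ its force points. Put $\rho_L=a/\lambda-2$, $\rho_R=-a/\lambda$ and $u=\rho_R+2$. By~\cite{SWi},
\[
M_t=g_t'(1)^{u^2/4}\,(g_t(1)-\xi_t)^{-u/2}\,(g_t(1)-V_t^R)^{-u\rho_R/4}\,(g_t(1)-V_t^L)^{-u\rho_L/4}
\]
is a positive local martingale until $1$ is swallowed, with $M_0=1$. The last factor is at least $1$, because $\rho_L<0$ and $g_t(1)-V^L_t$ increases. If the curve hits $[1-s,1)$ at time $t$, then $\xi_t=V_t^R$, and $g_t(1)-V_t^R\le4s\,g_t'(1)$ by the Koebe quarter theorem. Hence $M_t\ge(4s)^{-u^2/4}$. So this interval is hit with probability at most $(4s)^{u^2/4}$, and $u^2/4\ge1-a/\lambda$.

Now let $\phi:\DD\to O$ take $-i,i$ to $x,y$. Let $R_0$ be the part of $\phi^{-1}(R)$ in a fixed compact subarc of the open right half-circle. By scaling, a dyadic arc of generation $l$ meets $R_0$ with probability at most $C2^{-l(1-a/\lambda)}$. Fix $p\in(2a/\lambda,1)$. By H\"older's inequality and~\eqref{whitney}, the sum of $d_J^p$ over generation $l$ is at most $C2^{l(1-p/2)}$. Therefore
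\[
\EE\sum_{J:\,J\cap R_0\ne\emptyset}d_J^p\le C\sum_{l\geq 0}2^{l(a/\lambda-p/2)}<\infty .
\]
Since $p<1$, the observation after~\eqref{whitney} gives
\[
\big(\diam\phi(R_0\cap I)\big)^p\le2\sum_{J\subset I,\ J\cap R_0\neq\emptyset}d_J^p .
\]
Sum over the arcs $I$ of generation $l$ and let $l\to\infty$. This shows that $\phi(R_0)$ has zero $p$-dimensional Hausdorff measure. Countably many such sets cover $R\setminus\{x,y\}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{cell}]
We may assume that $x\ne y$. Take $a=\lambda/m$, where $m\ge3$ is an integer with $2/m<\eta$. We prove the statement for all heights $v\in\{0,a,2a,\dots\}$ by induction. If $v=0$, let $S$ be a crosscut of $O$ from $x$ to $y$. Then $S\cap\wh K\subset\{x,y\}$.

If $v\ge a$, explore $\mathbb A_{-a,2\lambda-a}$ in $O$ and let $R$ be as in Lemma~\ref{dimension}. By (T1), each gap $(x',y')$ of $R$ in the right boundary arc comes with a cell $O'$ of height $v-a$ which has $x'$ and $y'$ on its boundary. The induction hypothesis gives a continuum $S'\subset\overline{O'}$ containing $x'$ and $y'$. Let $S$ be the union of $R$ and all the sets $S'$.

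Both $\zeta$ and $\partial O$ are continuous simple curves, so only finitely many of the cells $O'$ exceed any given diameter. Thus $S$ is obtained from an arc by replacing disjoint subarcs with continua which contain the same endpoints and whose diameters tend to zero. Such a set is a continuum. Finally, $R\subset\partial O$, $\dim R\le2/m<\eta$, and the heights revealed in this step are $v-a$ and $v-a+2\lambda$.
\end{proof}

\section{Proof of Theorem~\ref{encircle}}\label{sec-encircle}

We use the nested annuli
\[
V=\{4<|x|<5\},\qquad U=\{3<|x|<6\},\qquad W=\{2<|x|<7\}.
\]
Consider a loop of $\LL^1$ which is not contained in $U$. A \emph{short strand} of this loop is a piece which starts at the first visit to $\overline V$ after a visit to $\mathbb C\setminus U$, and ends at the next exit from $U$. A \emph{long strand} is defined in the same way with $(U,W)$ in place of $(V,U)$. In total there are finitely many strands of each kind.

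We use the Markov property of the loop soup in the following form (see~\cite{LJ,Wer}). Erase the short strands, keeping their endpoints, and erase the loops contained in $U$. Given what remains, the strands are independent Brownian motions conditioned to exit $U$ at the prescribed points, and the erased loops form an independent colored soup in $U$. The same holds for long strands, and it holds simultaneously for disjoint annuli.

The proof has three steps. We show that a loop-erased strand can be cut at a dense set of places. We deduce that a finite cut of $V$ has positive conditional probability given the critical clusters. We then show that this probability is bounded below on many scales around every point of $A$.

\subsection{Cutting a loop-erased strand}

Let $\gamma$ be a simple curve, and let $\mathcal M$ and $\mathcal N$ be independent soups with central charges $2$ and $c$. Keep only their loops of diameter at most $\delta$. To $\gamma$ add the kept loops of $\mathcal M$ which meet it. Then add the clusters of kept loops of $\mathcal N$ which meet the resulting set. Let $Z_\delta(\gamma)$ be the closure of this union. By Lemma~\ref{small}, $Z_\delta(\gamma)$ decreases to $\gamma$ in the Hausdorff distance as $\delta\to0$.

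A point $p\in\gamma$ is a \emph{gate} if, for some $\delta>0$, there is an arc which passes through $p$ from one side of $\gamma$ to the other and meets $Z_\delta(\gamma)$ only at $p$. By Lemma~\ref{small}, this property depends only on the curve and the loops in an arbitrarily small neighborhood of $p$. It is conformally invariant.

\begin{lem}\label{gates}
If $\gamma$ is a radial SLE$_2$ independent of $\mathcal M$ and $\mathcal N$, then a.s.\ the gates are dense in $\gamma$.
\end{lem}
\begin{proof}
Suppose first that $\gamma$ is a chordal SLE$_2$. Perform the above construction with all the loops and fill in the result. This gives the set in Theorem~\ref{restriction}, and it contains every $Z_\delta(\gamma)$. An interior point of the domain at which the two boundaries meet lies on $\gamma$, and is accessible from both the left and the right complementary domains. So it is a gate. Hence gates accumulate at the starting point of $\gamma$.

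Now let $\gamma$ be radial, and condition on it up to a rational time $t$. The law of a short initial piece of its future is absolutely continuous with respect to that of a chordal SLE$_2$ in the slit domain~\cite{SWi}. The loops contained in the slit domain form independent soups there. Since being a gate is a local property, gates accumulate at $\gamma(t)$.
\end{proof}

\subsection{A finite cut has positive conditional probability}

A \emph{configuration} $\omega$ consists of finitely many short strands, recorded by their ranges and endpoints, and a colored collection of loops in $U$. We do not record the colors of the strands. Let $\mathbb Q_n$ be the law of the following configuration. The strands are $n$ independent Brownian motions, started from normalized length measure on $\partial V$ and stopped on exiting $U$. The loops form an independent colored critical soup in $U$. To a configuration we associate three objects.
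\begin{itemize}
\item $Y(\omega)$ consists of the endpoints of the strands and the closures of the clusters formed by the strands and the loops of both colors.
\item $Z(\omega)$ is the closure of the union of the strands and of those clusters of black loops which meet a strand or are not contained in $V$.
\item $\mathsf C$ is the event that $V$ contains a closed path with winding number one about $0$ which meets $Z(\omega)$ in a finite set.
\end{itemize}
Suppose that $\omega$ comes from $\LL^1$, and that $K$ is the closure of a black cluster not contained in $U$. Then
\begin{equation}\label{KinZ}
K\cap V\subset Z(\omega).
\end{equation}
Indeed, a loop which is not contained in $U$ visits $V$ only along strands. A loop of our cluster which is contained in $U$ is linked by black loops in $U$ to a loop which is not, and the last contact occurs either on a strand or outside $V$.

Define $q(\omega)=\mathbb Q_n[\mathsf C\mid Y](\omega)$, where $n$ is the number of strands of $\omega$.

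\begin{prop}\label{positive}
For each $n\ge0$, we have $q>0$ almost surely under $\mathbb Q_n$.
\end{prop}
\begin{proof}
Let $\omega$ have law $\mathbb Q_n$. On a larger probability space we will construct configurations $\omega_\delta$, for $\delta>0$, such that
\begin{enumerate}
\item[(1)] $Y(\omega_\delta)=Y(\omega)$;
\item[(2)] the law of $\omega_\delta$ is absolutely continuous with respect to $\mathbb Q_n$;
\item[(3)] a.s., $\omega_\delta\in\mathsf C$ for all small $\delta$.
\end{enumerate}
This suffices. The set $\{q=0\}$ depends only on $Y$. If it had positive probability, then (1) and (3) would give $\PP[\omega_\delta\in\mathsf C\cap\{q=0\}]>0$ for some $\delta$. By (2) we would have $\mathbb Q_n[\mathsf C\cap\{q=0\}]>0$, contrary to the definition of $q$.

\emph{Construction.} A strand which exits $U$ through a given boundary circle is a Brownian motion in a disk of the Riemann sphere, conditioned on the positive-probability event that it misses the other circle. Apply Theorem~\ref{lerw} in this disk. Given the SLE$_2$ curve, the conditioning involves only loops which are not contained in $U$. So we can realize the $i$th strand as the union of a simple curve $\gamma_i$ and the loops which it meets in an independent soup $\mathcal M_i$ of central charge $2$ in $U$. Given its starting point and exit circle, the law of $\gamma_i$ is absolutely continuous with respect to radial SLE$_2$.

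To obtain $\omega_\delta$, detach from each strand its loops of diameter larger than $\delta$ and add them to the collection of loops. Then color all loops of diameter larger than $\delta$ white.

\emph{Proof of (1).} Every detached loop still meets its curve $\gamma_i$. So the clusters are unchanged as subsets of the plane, and so are the endpoints.

\emph{Proof of (2).} The loops in $U$ of diameter larger than $\delta$, which we call large, have finite $\mu$-mass. Given $\gamma_i$, there is thus a positive probability that the $i$th strand has no large loop. Hence the law of the new strand is absolutely continuous with respect to that of the old one. The new strands are independent of each other and of the small colored loops.

Given the curves $\gamma_i$ and all small loops, the large loops of $\omega_\delta$ form a Poisson process with finite intensity
\[
\Big(\tfrac12+\#\{i:\ell\cap\gamma_i\ne\emptyset\}\Big)\mu(d\ell).
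\]
Its law is absolutely continuous with respect to that of the Poisson process of large loops with intensity $\frac{1-c}2\mu$, because $c<1$. The latter process describes the large loops under $\mathbb Q_n$, given the positive-probability event that none of them is black.

\emph{Proof of (3).} Let $\mathcal N$ be the black soup in $U$, and define $Z_\delta(\gamma_i)$ using $\mathcal M_i$ and $\mathcal N$. By Lemma~\ref{small}, on any compact subset of $V$ we have $Z(\omega_\delta)\subset\bigcup_iZ_\delta(\gamma_i)$ for small $\delta$.

Let $\Gamma=\bigcup_i\gamma_i$. Let $F$ consist of the endpoints of the curves and the points lying on two of them. Points are polar for Brownian motion, so a.s.\ a countable dense subset of each $\gamma_i$ is missed by the other strands. Thus the compact set $F$ contains no subarc of any $\gamma_i$, and so is totally disconnected. Such a set does not separate any connected open set. Consequently $V\setminus F$ contains a closed path with winding number one.

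By the Schoenflies theorem, we can cover this path by finitely many topological disks with closures in $V$, each of which either misses $\Gamma$, or meets just one $\gamma_i$ and is cut by it into two components. Subdivide the path into pieces which each lie in one disk, and move the subdivision points slightly so that they are off $\Gamma$. By Lemma~\ref{gates}, each piece can be replaced within its disk by a path which avoids $\Gamma$, except possibly for one passage along an arc through a gate. The winding number does not change. For small $\delta$, the new path meets $\bigcup_iZ_\delta(\gamma_i)$ only at these finitely many gates.
\end{proof}

\subsection{Uniformity near a bounded local set}

Let $r_j=10^{-j}$. Fix $z$ and $k$ with $B(z,7r_k)\subset D$. For $k<j\le2k$, set $W_j=z+r_jW$, and define $U_j$ and $V_j$ similarly. The annuli $W_j$ are disjoint. Let $N_j$ be the number of long strands for $(U_j,W_j)$. Let $\omega_j$ be the configuration for $(V_j,U_j)$, translated and scaled to $(V,U)$. Let $\mathcal G$ be the $\sigma$-algebra of what remains after we erase, for all these $j$, the long strands and the loops contained in $W_j$.

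We first show that points of bounded height see few strands.

\begin{lem}\label{few}
For $b,\ep>0$ there is $n_0=n_0(b,\ep)$ such that, for every $b$-bounded local set $A$ and every $J\subset\{k+1,\dots,2k\}$,
\[
\PP\big[\dist(z,A)\le r_{2k},\ N_j>n_0\text{ for all }j\in J\big]\le2\ep^{|J|}.
\]
\end{lem}
\begin{proof}
Let $f_j=r_j^{-2}\mathbf 1_{U_j}$ and $f=\sum_{j\in J}f_j$. Take the occupation measure of the loops not contained in $W_j$, add the centered occupation field of the loops contained in $W_j$, and let $T_j$ be the integral of $f_j$ against this sum. Set $T=\sum_{j\in J}T_j$. We show that $T$ is large if there are many strands and small if $z$ is near $A$.

\emph{Lower bound.} The centered part of $T_j$ is a compensated Poisson sum of nonnegative terms with a fixed finite variance $s^2$. So the exponential of its negative has mean at most $e^{s^2/2}$. A long strand starts on $\partial U_j$. By Harnack's inequality and scaling, the integral $t$ of $f_j$ along it satisfies $\EE[e^{-t}\mid\mathcal G]\le\beta$ for a universal $\beta<1$. By conditional independence and Markov's inequality, for each $M>0$,
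\begin{equation}\label{lower}
\PP\big[T\le M|J|,\ N_j>n_0\text{ for all }j\in J\big]\le\big(e^{M+s^2/2}\beta^{n_0}\big)^{|J|}.
\end{equation}

\emph{Upper bound.} Write $\Phi_\delta$ for circle averages of radius $\delta$. For $x\in U_j$, let $v_\delta(x)$ be the variance of the circle average at $x$ of a zero-boundary GFF in $W_j$. Then $v_\delta(x)=\frac1{2\pi}\log(r_j/\delta)+O(1)$. The mean occupation density at $x$ of the loops not contained in $W_j$ is $\frac12(G_D-G_{W_j})(x,x)$. So Theorem~\ref{coupling}(b) gives, in $L^2$,
\begin{equation}\label{wick}
T=\lim_{\delta\to0}T^\delta,\qquad T^\delta=\frac12\int(\Phi_\delta^2-v_\delta)f\,dx .
\end{equation}

Condition on $(A,h_A)$ and assume that $\dist(z,A)\le r_{2k}$. The components of $D\setminus A$ are simply connected, so the Koebe growth theorem yields
\[
G_{D\setminus A}(x,y)\le\frac1\pi\operatorname{arsinh}\sqrt{\frac{\dist(x,A)}{|x-y|}} .
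\]
For $x\in W_j$ we have $\dist(x,A)\le8r_j$. Hence
\begin{equation}\label{green}
G_{D\setminus A}(x,y)\le
\begin{cases}
\frac1{2\pi}\log\frac{r_j}{|x-y|}+C,& x,y\in W_j,\\[2pt]
C\,10^{-|i-j|/2},& x\in W_j,\ y\in W_i,\ i\ne j.
\end{cases}
\end{equation}

In the Hilbert space $L^2(f\,dx)$, write $\Phi_\delta=X+h$, where $X$ is centered Gaussian and $|h|\le b$. Let $\Sigma$ be the covariance operator of $X$. For small $\delta$, \eqref{green} gives $\operatorname{Var}X(x)\le v_\delta(x)+C$. Therefore
\[
2T^\delta\le\big(\|X\|^2-\operatorname{tr}\Sigma\big)+2\langle X,h\rangle+C(1+b^2)|J| .
\]
By~\eqref{green}, the $(i,j)$ block of $\Sigma$ has Hilbert--Schmidt norm at most $C10^{-|i-j|/2}$, uniformly in $\delta$. Thus $\|\Sigma\|\le C$ and $\|\Sigma\|_{\rm HS}^2\le C|J|$. Diagonalizing $\Sigma$, we find a universal $\theta>0$ such that
\[
\EE\, e^{\theta(\|X\|^2-\operatorname{tr}\Sigma)}\le e^{C\|\Sigma\|_{\rm HS}^2}\le e^{C|J|},
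\qquad
\EE\, e^{2\theta\langle X,h\rangle}=e^{2\theta^2\langle h,\Sigma h\rangle}\le e^{Cb^2|J|}.
\]
By the Cauchy--Schwarz inequality, \eqref{wick} and Fatou's lemma, the conditional mean of $e^{\theta T}$ is at most $e^{C(1+b^2)|J|}$. So for a suitable $M=M(b,\ep)$,
\[
\PP\big[\dist(z,A)\le r_{2k},\ T>M|J|\big]\le\ep^{|J|}.
\]
Now choose $n_0$ so that the right side of~\eqref{lower} is at most $\ep^{|J|}$.
\end{proof}

\begin{lem}\label{tight}
Given $\mathcal G$, the configurations $\omega_j$ are independent. For each $n_0$ and $\ep>0$ there is $q_0\in(0,1)$, not depending on $z,k,j$, such that $\PP[q(\omega_j)<q_0\mid\mathcal G]\le\ep$ on the event $\{N_j\le n_0\}$.
\end{lem}
\begin{proof}
The configuration $\omega_j$ is a function of the long strands and the loops in $W_j$, which gives the independence. For the second claim, scale to $(V,U,W)$.

The Poisson kernels of $W$ from $\partial U$, and of $U$ from $\partial V$, are bounded above and below. The Poisson kernel of $W\setminus\overline V$ from $\partial U$ is bounded above. In particular, the number of short strands in a long strand has a geometric tail, uniformly in its endpoints. The loops in $W$ contribute a finite number of short strands, with a fixed law. So on $\{N_j\le n_0\}$ the number $n$ of short strands is tight, uniformly in the conditioning.

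By the strong Markov property, the joint density of their endpoints is a finite sum of products of the above kernels, divided by the Poisson kernels of the long strands and multiplied by bounded combinatorial factors. Given these endpoints, the configuration has the same conditional law as under $\mathbb Q_n$. Hence, on the event that there are $n$ short strands (listed in random order), the conditional law of $\omega_j$ is at most $C(n_0,n)\mathbb Q_n$. By Proposition~\ref{positive}, $\mathbb Q_n[q<q_0]\to0$ as $q_0\to0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{encircle}]
We may assume that $E$ lies in a fixed compact set $D'\subset D$. Choose $\ep$ with $2\ep^{1/3}\le10^{-5}$. Then choose $n_0$ by Lemma~\ref{few} and $q_0$ by Lemma~\ref{tight}. Define $\eta>0$ by
\[
10^{-2\eta}=(1-q_0)^{1/3}.
\]
This number depends only on $b$ and $c$.

Call $(z,k)$ \emph{favorable} if $q(\omega_j)\ge q_0$ for at least $k/3$ of the indices $j\in(k,2k]$. If this fails, then either at least $k/3$ indices have $N_j>n_0$, or at least $k/3$ have $N_j\le n_0$ and $q(\omega_j)<q_0$. A union bound over sets of indices gives
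\[
\PP\big[\dist(z,A)\le r_{2k},\ (z,k)\text{ is not favorable}\big]\le3\cdot2^k\ep^{k/3}\le3\cdot10^{-5k}.
\]
Let $\Lambda_k$ be the set of points of $r_{2k+1}\mathbb Z^2$ within distance $r_{2k}$ of $D'$. It has $O(10^{4k})$ elements. By the Borel--Cantelli lemma, a.s.\ for all large $k$,
\begin{equation}\label{allgood}
(z,k)\text{ is favorable for every }z\in\Lambda_k\text{ with }\dist(z,A)\le r_{2k}.
\end{equation}

Next we claim that, for each fixed $(z,k)$,
\begin{equation}\label{quenched}
\PP\big[(z,k)\text{ is favorable and }\omega_j\notin\mathsf C\text{ for all }j\in(k,2k]\ \big|\ \Phi\big]\le(1-q_0)^{k/3}=r_{2k}^\eta .
\end{equation}
Let $\mathcal H$ be generated by the variables $Y(\omega_j)$ and by what remains after we erase the short strands and the loops in the annuli $U_j$. By the Markov property, the events $\{\omega_j\in\mathsf C\}$ are conditionally independent given $\mathcal H$, with probabilities $q(\omega_j)$.

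The closures of the clusters of $\LL^1$ are $\mathcal H$-measurable. To see this, consider the closures recorded in the $Y(\omega_j)$, the unerased loops, and the unerased arcs of loops. Each of these sets lies in the closure of one cluster. Two of them which come from the same cluster are linked by a finite chain of such sets. Two which come from different clusters are disjoint, by Theorem~\ref{coupling}(a). So these sets determine the cluster closures. By Theorem~\ref{coupling}(b), $\Phi$ is then conditionally independent of the $\omega_j$ given $\mathcal H$. Being favorable is $\mathcal H$-measurable, and~\eqref{quenched} follows.

Now condition on $\Phi$, so that $A$ and $E$ are deterministic. Since $\dim E<\eta$, for each $m$ we can cover $E$ by balls $B(z_i,r_{2k_i})$ which meet $E$ and satisfy
\[
k_i\ge m,\qquad z_i\in\Lambda_{k_i},\qquad \sum_ir_{2k_i}^\eta\le2^{-m}.
\]
By~\eqref{allgood}, \eqref{quenched} and the Borel--Cantelli lemma, a.s.\ the following holds for all large $m$. For every $i$, the event $\mathsf C$ occurs around $z_i$ at some scale $j\in(k_i,2k_i]$. The corresponding closed path winds around $B(z_i,r_{2k_i})$, so it contains a Jordan curve which surrounds this ball and has diameter at most $r_m$. By~\eqref{KinZ}, the curve has finite intersection with the closure of every black cluster of diameter larger than $2r_m$. Hence every point of $E$ is encircled.
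\end{proof}

\section{Open problems}\label{sec-open}

\begin{enumerate}
\item[\textbf{(I)}] Sierpi\'nski carpets are not conformally removable~\cite{Nta}, so neither are critical clusters. Is the closure of a cluster removable for every $c<1$? The argument of~\cite{KMS} for SLE suggests starting from a quantitative form of Theorem~\ref{crossable}.
\item[\textbf{(II)}] Our proof gives no bound on the graph distance between two holes, because Proposition~\ref{positive} is not quantitative. How does this distance behave as $c\uparrow1$? Does a rescaled version converge to a conformally invariant metric on the holes of a critical cluster?
\item[\textbf{(III)}] The exact threshold for SLE$_\kappa$ asked for in~\cite{GP} is not determined by our results. The threshold is explicit here because, at $c=1$, the field provides crossings of arbitrarily small dimension. Does SLE$_\kappa$ have such crossings at its threshold?
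\end{enumerate}

\end{document}
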